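\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\usepackage{times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Ent}{\mathsf H}

\title{Two-distance sets with a prescribed distance ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The squared distances of a large two-distance set in $\R^d$ are in the ratio
$(k-1):k$ for an integer $k$. We prove that such a set has
$O\bigl((d^2/k+k^2d)\log^2d\bigr)$ points, and also at most
$d^2/(k(k-1))+k^{O(1)}d$ points. Hence Steiner systems are asymptotically
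optimal for every fixed $k$, and a two-distance set of quadratic size has
either $k=O(1)$ or $k=\Omega(\sqrt d/\log d)$. We also show that a primitive
strongly regular graph with smallest eigenvalue $-k$ and second eigenvalue at
least $Ck^3$ is a Steiner graph or a Latin square graph. The best previous
exponent in this theorem of Neumaier was $5$, and no exponent below $8/3$ is
possible.
\end{abstract}
\maketitle

\section{Introduction}

A two-distance set in $\R^d$ has at most $\binom{d+2}{2}$ points, by a theorem
of Blokhuis~\cite{Blokhuis}. Solymosi and Yip~\cite{SY} showed that over finite
fields this bound is attained in all dimensions but one, and is even exceeded
in characteristic $3$. This raises the question of how much more the
positivity of the Euclidean form can give. We show that for most distance
ratios it saves a power of $d$.

Larman, Rogers and Seidel~\cite{LRS} proved that if a two-distance set in
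$\R^d$ has more than $2d+3$ points, then its squared distances are in the
ratio $(k-1):k$ for an integer $k$ with $2\le k\le(1+\sqrt{2d})/2$. Let
$N(d,k)$ be the largest size of a two-distance set in $\R^d$ with this ratio.
Sets of quadratic size are known at both ends of the range of $k$. The
incidence vectors of the blocks of a Steiner system $S(2,k,d+1)$ form such a
set, so Wilson's theorem~\cite{Wilson} gives
\begin{equation}\label{eq:steiner}
 N(d,k)\ge \frac{d^2}{k(k-1)}-O_k(d);
\end{equation}
this construction appears in~\cite{LRS}. At the other end, the equiangular
lines of de Caen~\cite{deCaen} give $\frac29(d+1)^2$ points with $k$ of order
$\sqrt d$.

The known upper bounds also concern the two ends. Bu, Lee, Sheng, Tsai, Yi and
Yu~\cite{Bu} showed that $N(d,2)=\binom{d+1}2$ for $d\ge9$. Chen and
Yu~\cite{ChenYu} bounded $N(d,k)$ when $(2k-1)^2>d+1$. For the special case of
equiangular lines, Glazyrin and Yu~\cite{GY} proved the bound $O(k^2d)$. For
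general two-distance sets with, say, $k\approx d^{1/3}$, we know of no earlier
bound of smaller order than $d^2$.

Theorem~\ref{thm:general} shows that, for all $d,k\ge2$,
\[
 N(d,k)\le C\Bigl(\frac{d^2}{k}+k^2d\log d\Bigr)\log d.
\]
By de Caen's examples, the second term cannot be lowered by more than
logarithmic factors when $k$ has order $\sqrt d$. Theorem~\ref{thm:steiner}
shows that
\[
 N(d,k)\le\frac{d^2}{k(k-1)}+k^Cd,
\]
which matches inequality~\eqref{eq:steiner} for every fixed $k$. Together these
bounds imply Corollary~\ref{cor:gap}: in high dimensions, a two-distance set
with $\eps d^2$ points has either $k(k-1)\le1/\eps$ or
$k\ge c\sqrt{\eps d}/\log d$. Thus, up to a logarithm, the two classical
constructions occupy the only ranges of $k$ in which Blokhuis' bound has the
correct order.

The most symmetric two-distance sets come from strongly regular graphs.
Consider a primitive strongly regular graph with parameters
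$(n,\Delta,\lambda,\mu)$ and eigenvalues $\Delta>r>-k$, where $k$ is an
integer. Neumaier~\cite{Neumaier} proved that it is a Steiner graph or a Latin
square graph once $r\ge Ck^2\mu$. Koolen, Lv, Markowsky and Park~\cite{KLMP}
weakened this condition to $\lambda\ge Ck\mu$. The known bound on $\mu$ has
order $k^4$, so these results apply when $r\ge Ck^6$ and $r\ge Ck^5$,
respectively. Theorem~\ref{thm:srg} shows that
\[
 r\ge Ck^3
\]
is enough. The exponent cannot be lowered below $8/3$, since the graphs of type
$E_6(q)$ have $k=q^3+1$ and $r\sim q^8$; see~\cite{BvM}.

All three proofs find large subsets that are almost equilateral. We obtain
them from directions in which the third moment of the set is nearly as large
as possible. For strongly regular graphs, the comparison of third and fourth
moments that we use is related to the $4$-clique bound of Bondarenko, Prymak
and Radchenko~\cite{BPR}. In general the Gram matrix has eigenvalues of many
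different sizes, and the main difficulty is to separate them. We do this with
the strong subadditivity of von Neumann entropy~\cite{LR}, guided by an analogy
with the quantum no-broadcasting theorem~\cite{BCFJS}. Schur products were used
in a different way by Jin, Milojevi\'c, Tomon and Zhang~\cite{JMTZ} to find
large cliques in graphs whose least eigenvalue is small in absolute value.

Section~\ref{sec:gram} collects elementary facts on Gram matrices.
Section~\ref{sec:cubic} finds the directions of large third moment at a single
scale, and Section~\ref{sec:srg} applies this to strongly regular graphs.
Section~\ref{sec:entropy} contains the entropy argument and the general bound.
Section~\ref{sec:steiner} proves the optimality of Steiner systems. Constants
$c,C$, and implied constants without a subscript, are positive and absolute.

\section{Gram matrices and almost equilateral subsets}\label{sec:gram}

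Throughout, $k\ge2$ is an integer and $X\subset\R^d$ is a finite set whose
squared distances lie in $\{2k-2,2k\}$. Two points are \emph{adjacent} if they
are at the shorter distance. Let $A$ be the adjacency matrix, and put
\[
 K=kI+A,\qquad \kappa=k(k-1),\qquad K(f,g)=f^TKg.
\]
Then $K_{xy}=k-\frac12|x-y|^2$, and the entrywise square of $K$ is
\begin{equation}\label{eq:schur}
 K\circ K=K+\kappa I.
\end{equation}
If $\sum_xf_x=0$, then $K(f,f)=|\sum_xf_xx|^2\ge0$. The matrix $K$ itself need
not be positive semidefinite, but a large principal submatrix nearly is.

\begin{lemma}\label{lem:psd}
Let $0<\eta\le1$ and $|X|\ge k$. There are $Y\subseteq X$ with
$|Y|\ge\eta|X|/6$ and $t\in\R^Y$ with $t_x^2\le\eta$ for all $x$, such that
$K|_Y+tt^T$ is positive semidefinite of rank at most $d+1$.
\end{lemma}

\begin{proof}
Let $\sigma$ minimize $K(\sigma,\sigma)$ over probability vectors, and put the
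origin at $\sum_x\sigma_xx$. Then $K_{xy}=\ip xy+a_x+a_y$, where
$a_x=(k-|x|^2)/2$. With $\bar a=\sum_x\sigma_xa_x$, minimality gives
\[
 a_x+\bar a=(K\sigma)_x\ge K(\sigma,\sigma)=2\bar a\ge0,
\]
so $a_x\ge0$. The mean entry of $K$ is at most $2$, so the mean of the $a_x$
is at most $1$. Hence at least half of them lie in $[0,2]$. It follows that,
for some $\alpha\ge\eta$, the set $Y=\{x:\alpha-\eta\le a_x\le\alpha\}$ has at
least $\eta|X|/6$ points. Put $t_x=(\alpha-a_x)/\sqrt{2\alpha}$ and
$b_x=(\alpha+a_x)/\sqrt{2\alpha}$. Then $t_x^2\le\eta$ on $Y$, and
$K_{xy}+t_xt_y=\ip xy+b_xb_y$.
\end{proof}

Call vectors $(v_x)_{x\in X}$ \emph{admissible} if
$\ip{v_x}{v_y}\le K_{xy}+10^{-4}$ for all $x,y$. For a unit vector $u$, put
\[
 S(u)=\{x\in X:\ip u{v_x}\ge0.99\}.
\]

\begin{lemma}\label{lem:caps}
Let $(v_x)$ be admissible and let $u,u'$ be unit vectors.
\begin{enumerate}
\item[\textup{(i)}] If $u\perp u'$, then $|S(u)\cap S(u')|\le3k$.
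\item[\textup{(ii)}] If $\ell\ge10^9k^3$, $\sum_x\ip u{v_x}^2\le\ell$ and
$\sum_x\ip u{v_x}^3\ge(1-10^{-4})\ell$, then $|S(u)|\ge0.95\ell$.
\item[\textup{(iii)}] If $|S(u)|\ge10^4k$, then at most $0.021|S(u)|^2$
ordered pairs of distinct points of $S(u)$ are nonadjacent.
\end{enumerate}
\end{lemma}

\begin{proof}
If $W\subseteq X$ contains $e$ ordered pairs of distinct nonadjacent points,
then
\begin{equation}\label{eq:sum}
 \Bigl|\sum_{x\in W}v_x\Bigr|^2\le1.0001|W|^2+k|W|-e.
\end{equation}
The left-hand side is at least $1.96|W|^2$ for $W=S(u)\cap S(u')$, and at least
$0.98|W|^2$ for $W=S(u)$. This gives (i) and (iii).

For (ii), put $f_x=\ip u{v_x}$. By inequality~\eqref{eq:sum}, at most $4000k$
points have $f_x>1.0002$. Since $f_x^2\le2k$, they contribute at most
$10^{-4}\ell$ to $\sum f_x^3$. Summing over the other points gives
$\sum f_x^2(1.0002-f_x)\le4\cdot10^{-4}\ell$. Hence the points with $f_x<0.99$
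contribute at most $0.04\ell$ to $\sum f_x^2$, and so also to $\sum f_x^3$.
Therefore $1.0002^3|S(u)|\ge0.959\ell$.
\end{proof}

We also need a double count. Suppose that $m$ subsets of an $n$-set have total
size $\rho n$, where $\rho\ge2$, and that any two share at most $s$ points. By
convexity $n\rho(\rho-1)\le m^2s$, and so
\begin{equation}\label{eq:count}
 n\rho^2\le2m^2s.
\end{equation}

\section{Directions of large third moment}\label{sec:cubic}

We write $\|\cdot\|$ for the Frobenius norm of a matrix or tensor, and
$\|\cdot\|_{\rm op}$ for the operator norm.

\begin{proposition}\label{prop:cubic}
There is an absolute constant $\eps_0>0$ with the following property. Let
$(w_x)$ be finitely many vectors in a $D$-dimensional Euclidean space $H$, with
$\sum_xw_xw_x^T\preceq\ell I$. Put
\[
 T=\frac1\ell\sum_xw_x^{\otimes3},\qquad
 M=\frac1\ell\sum_xw_x^{\otimes4},\qquad
 \mathcal D=\|M\|^2-2\|T\|^2+D.
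\]
Then $\mathcal D\ge0$. If $\mathcal D\le\eps_0D$, then $H$ contains at least
$\eps_0D$ orthonormal vectors $u$ with
$\sum_x\ip u{w_x}^3\ge(1-10^{-4})\ell$.
\end{proposition}

\begin{proof}
Regard $T$ as a map $H\to H\otimes H$ and $M$ as an operator on $H\otimes H$.
Put $P=TT^*$ and $\Sigma=T^*T$. For a unit vector $h$ and $B\in H\otimes H$,
the Cauchy--Schwarz inequality gives $\ip{Th}B^2\le\ip{MB}B$. Thus
$0\preceq P\preceq M$, so $\|M-P\|^2\le\|M\|^2-\|P\|^2$. Since
$\|P\|=\|\Sigma\|$ and $\tr\Sigma=\|T\|^2$, we obtain
\begin{equation}\label{eq:defect}
 \|M-P\|^2+\|\Sigma-I\|^2\le\mathcal D.
\end{equation}

Write $\eps_0=\xi^6$, and assume $\mathcal D\le\xi^6D$. Suppose that fewer than
$\eps_0D$ vectors have been chosen; we find one more. Let $U$ be spanned by the
chosen vectors and the eigenvectors of $\Sigma$ with eigenvalue above
$1+\xi^2$. By inequality~\eqref{eq:defect}, $\dim U\le2\xi^2D$, and the trace
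of $\Sigma$ on $U$ is at most
\[
 \dim U+\sqrt{\dim U}\,\|\Sigma-I\|=O(\xi^2D).
\]
Project all $w_x$ onto $U^\perp$. This lowers $\|T\|^2$ by at most three times
that trace, and does not increase $\|M\|$. We may therefore replace $H$ by
$U^\perp$ and assume
\[
 \mathcal D=O(\xi^2D),\qquad\|\Sigma\|_{\rm op}\le1+\xi^2.
\]
By inequality~\eqref{eq:defect}, $\|M-P\|$ and $\|\Sigma-I\|$ are now
$O(\xi\sqrt D)$, while $\|T\|^2$ and $\|M\|^2$ are $(1+O(\xi))D$. It suffices
to find a unit vector $u$ with $T(u,u,u)\ge1-O(\xi)$.

The candidates are the vectors $u_{xy}=T^*(w_x\otimes w_y)$. First,
\begin{equation}\label{eq:u2}
 \sum_{x,y}|u_{xy}|^2\le\ell^2\|T\|^2=(1+O(\xi))\ell^2D.
\end{equation}
Let $T_a=(T_{abc})_{b,c}$ be the slices of $T$, and put
$\Phi(B)=\sum_aT_aBT_a$. Since $\sum_aT_a^2=\Sigma$,
\[
 |\ip{B'}{\Phi(B)}|=\Bigl|\sum_a\ip{T_aB'}{BT_a}\Bigr|
 \le(1+\xi^2)\|B\|\|B'\|.
\]
Also $|u_{xy}|^2=\ip{w_xw_x^T}{\Phi(w_yw_y^T)}$. Hence
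\begin{equation}\label{eq:u4}
 \sum_{x,y}|u_{xy}|^4=\ell^2\tr(M\Phi M\Phi)\le(1+O(\xi))\ell^2D.
\end{equation}

Next define $\Psi_{ijlmn}=\sum_{p,q}T_{ijp}T_{plq}T_{qmn}$. Summing over $x$
and $y$ first, we find
\begin{align*}
 \sum_{x,y}T(u_{xy},u_{xy},u_{xy})
 &=\ell^2\sum\bigl(T_{aa'a''}T_{abc}T_{bb'b''}\bigr)
             \bigl(T_{a'b'c'}T_{cc'c''}T_{a''b''c''}\bigr)\\
 &=\ell^2\sum\Psi_{a'a''cb'b''}\Psi_{a'b'ca''b''}
 =\ell^2\ip\Psi{\Psi'},
\end{align*}
where $\Psi'$ is $\Psi$ with its second and fourth indices exchanged. The
tensor $\Psi$ is obtained by applying $T$ to the first factor of $P$.
Replacing $P$ by the symmetric tensor $M$ shows that $\Psi$ is within
$O(\xi\sqrt D)$ of a tensor symmetric in its last three indices. The same
holds for the first three indices. Since $(2\,4)=(2\,3)(3\,4)(2\,3)$, it
follows that $\|\Psi-\Psi'\|=O(\xi\sqrt D)$. Moreover,
\[
 \|\Psi\|^2=\ip\Sigma{\Phi(\Sigma)}=\ip I{\Phi(I)}+O(\xi D)=(1+O(\xi))D.
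\]
Therefore
\[
 \sum_{x,y}T(u_{xy},u_{xy},u_{xy})\ge(1-O(\xi))\ell^2D.
\]
On the other hand, inequalities~\eqref{eq:u2} and~\eqref{eq:u4} give
$\sum_{x,y}|u_{xy}|^3\le(1+O(\xi))\ell^2D$. So some nonzero $u_{xy}$, once
normalized, is the required vector.
\end{proof}

\section{Strongly regular graphs}\label{sec:srg}

A primitive strongly regular graph with parameters $(n,\Delta,\lambda,\mu)$ and
eigenvalues $\Delta>r>-k$ satisfies the standard relations~\cite{BvM}
\[
 \Delta=\mu+kr,\qquad\lambda=\mu+r-k,\qquad n\mu=(\Delta-r)(\Delta+k).
\]
A \emph{Steiner graph} is the block intersection graph of a Steiner system
$S(2,k,v)$. A \emph{Latin square graph} is that of a transversal design with
$k$ groups. We quote two results, valid for integers $k\ge2$.
Neumaier~\cite{Neumaier} proved that
\begin{equation}\label{eq:mu}
 \mu\le k^3(2k-3).
\end{equation}
The second result is a weak form of the main theorem of~\cite{KLMP}: there is
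an absolute constant $C_0$ such that if $\lambda\ge C_0k\mu$, then the graph is
a Steiner graph or a Latin square graph.

\begin{theorem}\label{thm:srg}
There is an absolute constant $C$ such that, for every integer $k\ge2$, a
primitive strongly regular graph with smallest eigenvalue $-k$ and second
largest eigenvalue $r\ge Ck^3$ is a Steiner graph or a Latin square graph.
\end{theorem}

\begin{proof}
We prove that $\mu=O(k^2)$ for all large $C$, with an implied constant
independent of $C$. Since $\lambda\ge r-k$, this gives $\lambda\ge C_0k\mu$
when $C$ is large. By inequality~\eqref{eq:mu}, we may assume $k\ge6/\eps_0$.
The same inequality gives
\[
 \Delta+k\le3kr,\qquad
 p:=\frac{\Delta+k}n=\frac{\mu}{\mu+(k-1)r}\le\frac{2k^3}r.
\]

Put $\ell=r+k$. The matrix $G=kI+A-pJ$ is $\ell$ times an orthogonal projection
of rank $D=n(k-p)/\ell$. Hence it is the Gram matrix of a two-distance set of
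admissible vectors $v_x\in\R^D$ with $\sum_xv_xv_x^T=\ell I$. In the notation
of Proposition~\ref{prop:cubic},
\[
 \ell^2\mathcal D=\sum_{x,y}G_{xy}^2(G_{xy}-1)^2
 \le nk^4+4p^2n^2\le25nk^4,
\]
while $\ell^2D\ge nkr/2$. Thus $\mathcal D\le50D/C$. By
Proposition~\ref{prop:cubic} and Lemma~\ref{lem:caps}, there are sets
$S_1,\ldots,S_m$ of the form $S(u)$, with $\eps_0D\le m\le D$, such that each
has at least $0.95\ell$ points and any two share at most $3k$.

Suppose that we have $m$ sets of size at least $0.89\ell$, any two sharing at
most $s$ points. Their total size is at least $\eps_0kn/3\ge2n$, and
$m\le nk/r$. So inequality~\eqref{eq:count} gives $r^2=O(ns)$, and
\begin{equation}\label{eq:mus}
 \mu\le\frac{9k^2r^2}n=O(k^2s).
\end{equation}
With $s=3k$ we obtain $\mu=O(k^3)$. Hence $\mu\le r/100$ when $C$ is large.

Delete from $S_a$ the vertices with more than $0.4|S_a|$ nonneighbors in $S_a$.
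By Lemma~\ref{lem:caps}(iii), the remaining set $S_a'$ has at least $0.89\ell$
vertices. Any two of them have at least $0.2|S_a|-2>\mu$ common neighbors, so
$S_a'$ is a clique. If two of these cliques shared an edge, then
\[
 \lambda+2\ge|S_a'\cup S_b'|\ge1.78\ell-3k,
\]
contrary to $\lambda\le1.01r$. Hence inequality~\eqref{eq:mus} holds with
$s=1$.
\end{proof}

\section{An entropy argument and the general bound}\label{sec:entropy}

For a positive semidefinite matrix $\rho$ of trace $1$, put
$\Ent(\rho)=-\tr\rho\log\rho$. The \emph{marginal} of a tensor $\chi$ on some
of its factors is the partial trace of $\chi\chi^T$ over the other factors. For
a set $\mathsf A$ of factors, $\Ent(\mathsf A)$ is the entropy of the marginal
on $\mathsf A$, normalized to have trace $1$. We use four standard facts.
\begin{enumerate}
\item[(E1)] Complementary sets of factors have the same entropy.
\item[(E2)] $\Ent(\mathsf{ABC})+\Ent(\mathsf A)\le
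\Ent(\mathsf{AB})+\Ent(\mathsf{AC})$, by Lieb and Ruskai~\cite{LR}.
\item[(E3)] If $\rho,\rho'$ have order $N$ and
$\tau=\frac12\|\rho-\rho'\|_1$, then
$|\Ent(\rho)-\Ent(\rho')|\le\tau\log N+h(\tau)$, where $h$ is the binary
entropy; see~\cite{Audenaert}.
\item[(E4)] $\Ent(\rho)\le-\sum_i\rho_{ii}\log\omega_i$ for every positive
probability vector $\omega$.
\end{enumerate}
Here $\|\cdot\|_\theta$ is the Schatten norm, so $\|\cdot\|_1$ is the trace
norm.

The next proposition is the main step. The case $\theta=1$ gives
Theorem~\ref{thm:general}, and the case $\theta=3/2$ is used in
Section~\ref{sec:steiner}.

\begin{proposition}\label{prop:main}
There is an absolute constant $c>0$ with the following property. Let
$n=|X|\ge3$, $\theta\in\{1,\frac32\}$ and $0<\delta\le c/\log n$. Suppose that
$G=K+tt^T$ is the Gram matrix of vectors $v_x$ spanning a space $H$. Let
$\lambda_i$ be the nonzero eigenvalues of $G$, and put
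\[
 \bar\lambda_i=\max(\lambda_i,1),\qquad
 Z=\sum_i\lambda_i^\theta,\qquad Z_0=\sum_i\bar\lambda_i^{\theta-1}.
\]
Assume that
\begin{equation}\label{eq:hyp}
 \max_xt_x^2\le\delta,\qquad|t|^2\le\delta Z^{1/\theta},\qquad
 k^3Z_0\le\delta Z.
\end{equation}
Then $(v_x)$ is admissible, and there are orthonormal $u_1,\ldots,u_m\in H$
with
\[
 \sum_a|S(u_a)|^\theta\ge cZ,\qquad|S(u_a)|\ge cZ/Z_0\quad\text{for all }a.
\]
\end{proposition}

\begin{proof}
Let $\eps$ be a sufficiently small absolute constant and put $c=\eps^{10}$. No
implied constant below depends on $\eps$. Admissibility is clear. Since
$k^3/\delta\le Z/Z_0\le\tr G\le2kn$, we have $k\le n$.

The $\lambda_i$ are the eigenvalues of $F=\sum_xv_xv_x^T$, and we work in an
orthonormal eigenbasis of $F$. Put $q_x=F^{\theta/2-1}v_x$. The Gram matrix of
the $q_x$ is $Q=G^{\theta-1}$, taken to be zero on $\ker G$. Define
\[
 \chi_2=\sum_xq_x\otimes v_x\otimes v_x,\qquad
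 \chi_3=\sum_xq_x\otimes v_x\otimes v_x\otimes v_x.
\]
Name their factors $\mathsf R,\mathsf A,\mathsf B$ and
$\mathsf R,\mathsf A,\mathsf B,\mathsf C$, respectively.

\smallskip\noindent\emph{Step 1: the marginals.}
Let $L$ be the diagonal matrix with entries $t_x$. By
identity~\eqref{eq:schur},
\begin{equation}\label{eq:GG}
 G\circ G-G=\kappa I+2LGL-tt^T-(Lt)(Lt)^T.
\end{equation}
Let $E$ be the right-hand side with both minus signs changed to plus signs.
For positive semidefinite $B$ and any vectors $z_x$, the matrix
$\sum B_{xy}z_xz_y^T$ has trace norm $\sum B_{xy}\ip{z_x}{z_y}$. The marginals
of $\chi_3$ and $\chi_2$ on $\mathsf{RA}$ differ by
\[
 \sum_{x,y}(G\circ G-G)_{xy}(q_x\otimes v_x)(q_y\otimes v_y)^T,
\]
which therefore has trace norm at most $\ip{E\circ G}Q$. Likewise, the marginal
of $\chi_2$ on $\mathsf R$ differs from $\sum G_{xy}q_xq_y^T=F^\theta$ by at
most $\ip EQ$ in trace norm.

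Both bounds are $O(\delta Z)$. Indeed,
\[
 E\circ G=\kappa\operatorname{diag}(G)+2L(G\circ G)L+LGL+L^2GL^2,
\]
and $G\circ G\preceq G+\kappa I+2LGL$ by identity~\eqref{eq:GG}. Since
$\|G\|_\theta=Z^{1/\theta}$, each of $E$ and $E\circ G$ is thus bounded above
by a matrix $O(k^3)I+B$ with $\|B\|_\theta=O(\delta Z^{1/\theta})$. Now
$k^3\tr Q\le k^3Z_0\le\delta Z$, and H\"older's inequality gives
$\ip BQ\le\|B\|_\theta Z^{1-1/\theta}=O(\delta Z)$. In particular,
$\|\chi_2\|^2$ and $\|\chi_3\|^2$ are both $(1+O(\delta))Z$.

\smallskip\noindent\emph{Step 2: strong subadditivity.}
The tensor $\chi_3$ is symmetric in $\mathsf A,\mathsf B,\mathsf C$. So (E1)
and (E2) give
\[
 \Ent(\mathsf R)+\Ent(\mathsf A)\le2\Ent(\mathsf{RA})
\]
for $\chi_3$. This inequality involves only the marginal on $\mathsf{RA}$, a
matrix of order at most $n^2$. By Step~1 and (E3), it also holds for $\chi_2$,
up to an error $O(\delta\log(n/\delta))=O(\eps^5)$. But for $\chi_2$ we have
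$\Ent(\mathsf{RA})=\Ent(\mathsf B)=\Ent(\mathsf A)$. Hence, for $\chi_2$,
\begin{equation}\label{eq:entropy}
 \Ent(\mathsf R)\le\Ent(\mathsf A)+O(\eps^5).
\end{equation}

Let $\tau_{lij}$ be the coordinates of the symmetric tensor
$\sum_xv_x^{\otimes3}$. Choose a random triple $(l,i,j)$ with probability
$\lambda_l^{\theta-2}\tau_{lij}^2/\|\chi_2\|^2$. The laws of $l$ and $i$ are
the diagonals of the normalized marginals of $\chi_2$ on $\mathsf R$ and
$\mathsf A$. Let $\omega$ be the probability vector proportional to
$(\bar\lambda_l^\theta)$, and note that $|\log\omega_l|=O(\log n)$. Since
$\dim H\le Z_0\le\delta Z$, the normalized marginal on $\mathsf R$ is within
$O(\delta)$ of $\operatorname{diag}(\omega)$ in trace norm. Thus (E3) and (E4)
give
\[
 \Ent(\mathsf R)=-\mathbb E\log\omega_l+O(\eps^5),\qquad
 \Ent(\mathsf A)\le-\mathbb E\log\omega_i.
\]
By inequality~\eqref{eq:entropy},
$\mathbb E\log(\bar\lambda_i/\bar\lambda_l)\le O(\eps^5)$. On the other hand,
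the symmetry of $\tau$ gives
\[
 \mathbb E\log\frac{\bar\lambda_i}{\bar\lambda_l}
 =\frac1{2\|\chi_2\|^2}\sum_{l,i,j}\tau_{lij}^2
 \bigl(\lambda_l^{\theta-2}-\lambda_i^{\theta-2}\bigr)
 \log\frac{\bar\lambda_i}{\bar\lambda_l}.
\]
Every term of this sum is nonnegative. As $\theta\le3/2$, a term with
$|\log(\bar\lambda_i/\bar\lambda_l)|\ge\eps^2$ is at least
$\frac13\eps^4\lambda_l^{\theta-2}\tau_{lij}^2$. Consequently,
\begin{equation}\label{eq:same-scale}
 \mathbb P\bigl(|\log(\bar\lambda_i/\bar\lambda_l)|\ge\eps^2\bigr)=O(\eps),
\end{equation}
and the same holds with $j$ in place of $i$.

\smallskip\noindent\emph{Step 3: separating the scales.}
Partition $\R$ into intervals of length $\eps$, and group the indices into
blocks according to the interval containing $\log\bar\lambda_i$. Average over
translates of the partition and use estimate~\eqref{eq:same-scale}. For some
translate, $l,i,j$ lie in one block with probability $1-O(\eps)$.

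Let $D_b$ be the size of a block $b$ and $\ell_b$ its largest $\bar\lambda_i$.
Discard the blocks with $\ell_b<\eps Z/Z_0$. They contribute at most $\eps Z$
to $Z$, so by Step~1 they contain $l$ with probability $O(\eps)$. The other
blocks have $\ell_b\ge\eps k^3/\delta\ge10^9k^3$, and in them
$\bar\lambda_i=\lambda_i$.

Project the $v_x$ onto the span of the eigenvectors in $b$. Define
$T_b,M_b,\mathcal D_b$ from these projections as in
Proposition~\ref{prop:cubic}, with $\ell=\ell_b$. Summing over the retained
blocks, we have
\begin{gather*}
 \sum_b\ell_b^\theta D_b=(1+O(\eps))Z,\qquad
 \sum_b\ell_b^\theta\|T_b\|^2\ge(1-O(\eps))Z,\\
 \sum_b\ell_b^\theta\|M_b\|^2\le\|\chi_3\|^2\le(1+O(\eps))Z.
\end{gather*}
Hence $\sum_b\ell_b^\theta\mathcal D_b=O(\eps Z)$. All $\mathcal D_b$ are
nonnegative. So, if $\eps$ is small enough, the blocks with
$\mathcal D_b\le\eps_0D_b$ satisfy $\sum\ell_b^\theta D_b\ge Z/2$. By
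Proposition~\ref{prop:cubic} and Lemma~\ref{lem:caps}(ii), each such block
yields at least $\eps_0D_b$ orthonormal vectors $u$ with
$|S(u)|\ge0.95\ell_b$. Vectors from different blocks are orthogonal, and both
conclusions follow.
\end{proof}

\begin{theorem}\label{thm:general}
There is an absolute constant $C$ such that, for all integers $d,k\ge2$,
\[
 N(d,k)\le C\Bigl(\frac{d^2}k+k^2d\log d\Bigr)\log d.
\]
\end{theorem}

\begin{proof}
Let $c$ be as in Proposition~\ref{prop:main}. By Blokhuis' bound
$|X|\le\binom{d+2}2$, so we may assume $ck\ge2$. We may also assume $|X|>k$.
Put $\delta=c/\log|X|$, so that $1/\delta=O(\log d)$. Lemma~\ref{lem:psd}, with
$\eta=\delta$, gives a subset of size $n\ge\delta|X|/6$ and a matrix
$G=K+tt^T$ of rank at most $d+1$. If $n<k^2(d+1)/\delta$, we are done.

Otherwise take $\theta=1$. Then $Z\ge nk$ and $Z_0\le d+1$, so the
conditions~\eqref{eq:hyp} hold. Proposition~\ref{prop:main} gives at most $d+1$
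sets $S(u_a)$ of total size at least $ckn$. By Lemma~\ref{lem:caps}(i), any two
share at most $3k$ points. Inequality~\eqref{eq:count} now gives
$n(ck)^2\le6k(d+1)^2$. Hence $n=O(d^2/k)$.
\end{proof}

\section{Asymptotic optimality of Steiner systems}\label{sec:steiner}

\begin{theorem}\label{thm:steiner}
There is an absolute constant $C$ such that, for all integers $d,k\ge2$,
\[
 N(d,k)\le\frac{d^2}{k(k-1)}+k^Cd.
\]
\end{theorem}

We first find exact cliques, and then use them as the points of a partial
Steiner system.

\subsection{Large equilateral subsets}

For graphs with least eigenvalue at least $-k$, the next statement follows
from~\cite{JMTZ}. Our graphs may have one much smaller eigenvalue.

\begin{lemma}\label{lem:ramsey}
There is an absolute constant $C_1$ such that, for every integer $m\ge k$,
every subset of $X$ with at least $m^{C_1}$ points contains a clique or an
independent set of size $m$.
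\end{lemma}

\begin{proof}
Replacing $m$ by a fixed power, we may assume that $m$ is large. Suppose that
there is no independent set of size $m$. By Lemma~\ref{lem:psd}, pass to
$n=m^{20}$ points on which $G=K+tt^T\succeq0$ and $t_x^2\le m^{-3}$. By
Tur\'an's theorem $\one^TG\one\ge n^2/m$, so $G$ has an eigenvalue at least
$m^{19}$. For $\theta=3/2$ this gives $Z\ge m^{28.5}$, while
$Z_0\le\sqrt{n(n+\tr G)}\le2m^{20.5}$. The conditions~\eqref{eq:hyp} hold with
$\delta=1/m$, so some set $S=S(u)$ has at least $2m^7$ points. Delete the
points with more than $|S|/8$ nonneighbors in $S$. By
Lemma~\ref{lem:caps}(iii), there remains a set $W$ of size $w\ge m^7$ in which
every point has at most $w/6$ nonneighbors.

On $W$, put $B=K-J$, so that $B\circ B=\kappa I-B$. Write
$B_{xy}=(G_0)_{xy}+a_x+a_y$, where $G_0$ is the Gram matrix of $W$ about its
centroid. Here $a_x$ is the mean of row $x$ of $B$ minus half the mean of $B$,
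so $a_x\ge-1/5$. Let $f\perp\one$ be a unit eigenvector for the largest
eigenvalue $\Lambda$ of $G_0$. Then
\[
 \kappa-\Lambda=f^T(B\circ B)f
 =f^T(G_0\circ G_0)f+4\Lambda\sum_xa_xf_x^2+2\Bigl(\sum_xa_xf_x\Bigr)^2
 \ge-\frac45\Lambda.
\]
Thus $\Lambda\le5\kappa$, and $\|G_0\|^2\le\Lambda\tr G_0\le5k^3w$. If $W$ has
$e$ ordered nonadjacent pairs, then $|B\one|^2\le k^2w+ew/6$. Hence
\[
 \|G_0\|^2\ge\|B\|^2-\frac2w|B\one|^2\ge\frac23e.
\]
So $e\le7.5k^3w$, and Tur\'an's theorem gives a clique of size at least
$w/(8k^3)\ge m$.
\end{proof}

\subsection{Reduction to a set system}

Treating classes of large cliques as coordinates is an idea from the structure
theory of graphs with fixed smallest eigenvalue; see Kim, Koolen and
Yang~\cite{KKY}.

\begin{proposition}\label{prop:structure}
After the removal of at most $k^{O(1)}d$ points, $X$ is isometric to the set of
incidence vectors of a family of $k$-sets, any two of which share at most one
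element.
\end{proposition}

\begin{proof}
Put
\[
 m_1=10^4k^4,\quad m_2=m_1^3,\quad R=m_2^{C_1},\quad
 \gamma_1=4k^2/m_1,\quad\gamma=4k^2/m_2.
\]
In the arguments of $K(\cdot,\cdot)$, a point or a set stands for the uniform
probability vector on it.

Let $W$ be a clique or an independent set, and let $\nu$ be a probability
vector. Let $f$ be the restriction of $K\nu$ to $W$, minus its mean. Since
$K(W,\cdot)$ is constant on $W$, the Cauchy--Schwarz inequality on zero-sum
vectors gives $|f|^4=K(\nu-W,f)^2\le2k\cdot k|f|^2$. Thus
\begin{equation}\label{eq:variance}
 \text{the variance of $K\nu$ on $W$ is at most }2k^2/|W|.
\end{equation}
In particular, for $x\notin W$, the number $K(x,W)$ is within $4k^2/|W|$ of $0$
or $1$. This is also clear for $x\in W$.

Call a clique \emph{large} if it has $m_2$ points. For a large clique $W$, put
$S_W=\{x:K(x,W)\ge1-\gamma\}$. If $W'$ is another large clique, then the
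variance bound~\eqref{eq:variance} shows that $\varphi=K(W,W')$ satisfies
$\varphi(1-\varphi)\le2.5\gamma$. So $\varphi\le5\gamma$ or
$\varphi\ge1-5\gamma$. In the second case call $W$ and $W'$ \emph{close}. Then
$K(W-W',W-W')\le12\gamma$, and for every $x$,
\[
 |K(x,W-W')|\le|K(x-W,W-W')|+6\gamma\le\sqrt{24k\gamma}+6\gamma<\tfrac12.
\]
Hence close cliques have $S_W=S_{W'}$. Let $\mathcal E$ be a maximal family of
large cliques, no two of which are close.

Suppose first that $X$ has no independent set of size $m_1$. Then
$|\mathcal E|<m_1$. Otherwise random points from $m_1$ members of $\mathcal E$
would be distinct and independent with positive probability, because
$5\gamma m_1^2<1$. Every large clique lies in some $S_W$ with
$W\in\mathcal E$. By Lemma~\ref{lem:ramsey}, fewer than $R$ points lie outside
these sets. A large clique inside $S_W$ is close to $W$, so it contains a
neighbor of every $x\in S_W$. Thus each $x\in S_W$ has fewer than $R$
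nonneighbors in $S_W$. A clique has at most $d+1$ points, so
$|S_W|\le(R+1)(d+1)$. Hence $|X|\le k^{O(1)}d$, and we are done.

Now let $V$ be an independent set of size $m_1$, and put
$U=\{x:K(x,V)\ge1-\gamma_1\}$. If $U$ is nonempty, then
\[
 0\le K(U-V,U-V)\le\frac k{|U|}-1+3\gamma_1,
\]
so $|U|\le2k$. Remove $U$, and choose $\mathcal E$ afresh in the remaining set.
Put the origin at the centroid of $V$. Then $\ip xy$ is within $2\gamma_1$ of
$K_{xy}$ for all remaining $x,y$. Let $e_W$ be the centroid of $W$. Up to
errors of at most $3\gamma_1$, the vectors $e_W$ with $W\in\mathcal E$ are
orthonormal, and $\ip x{e_W}$ is the indicator of $x\in S_W$.

Put $B_x=\{W\in\mathcal E:x\in S_W\}$, and note that $3\gamma_1(k+2)^2<0.01$.
We have $|B_x|\le k$, since otherwise subtracting $k+1$ of the corresponding
centroids from $x$ would leave a vector of negative squared length. Define
\[
 r_x=x-\sum_{W\in B_x}e_W,\qquad E_{xy}=K_{xy}-|B_x\cap B_y|\in\mathbb Z.
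\]
Both $\ip{r_x}y$ and $\ip{r_x}{r_y}$ are within $0.01$ of $E_{xy}$. Also
$|r_x|^2\le2k$, and $|\ip{r_x}{e_W}|\le0.01$ for $W\in\mathcal E$.

The centroid of any large clique is within $\sqrt{12\gamma}$ of some $e_W$ with
$W\in\mathcal E$. The centroid of an independent set of size $m_2$ has squared
length at most $3\gamma_1$. In both cases the inner product of the centroid
with $r_x$ has absolute value below $1/2$. Hence neither $\{y:E_{xy}\ge1\}$ nor
$\{y:E_{xy}\le-1\}$ contains such a clique or independent set. By
Lemma~\ref{lem:ramsey}, every row of $E$ has fewer than $2R$ nonzero entries.

Let $X_1=\{x:|B_x|<k\}$. There is a subset of $X_1$ of size at least
$|X_1|/(2R)$ on which $E$ is diagonal. Its diagonal entries are positive and
$K-E$ is a Gram matrix, so $K$ is positive definite on this subset. The subset
is therefore affinely independent, and $|X_1|\le2R(d+1)$. Remove $X_1$. The
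remaining points have $|r_x|^2\le0.01$, so $E$ vanishes on them. That is,
$K_{xy}=|B_x\cap B_y|$, as required.
\end{proof}

\subsection{Counting the blocks}

The ground set in Proposition~\ref{prop:structure} may have more than $d+1$
elements. We control it by the trace estimate used for design matrices
in~\cite{BDWY}.

\begin{proof}[Proof of Theorem~\ref{thm:steiner}]
Consider $n$ sets of size $k$, any two sharing at most one element, whose
incidence matrix has rank $s$. We claim that
\[
 n\le s^2/\kappa+k^6s.
\]
The theorem then follows from Proposition~\ref{prop:structure}, where
$s\le d+1$.

We use induction on $s$, the case $s=0$ being trivial. Let the union of the
sets have $v$ elements. If one of them lies in at most $s/k^2$ sets, delete
these sets. The rank drops, and the claim follows by induction.

Otherwise, consider the $v$ rows of the incidence matrix, scaled to unit
length, and let $\Gamma$ be their Gram matrix. An element of degree $\Delta$
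shares a set with exactly $\Delta(k-1)$ other elements, each of degree more
than $s/k^2$. So the squares of the off-diagonal entries in each row of
$\Gamma$ sum to at most $k^3/s$. Hence
\[
 v^2=(\tr\Gamma)^2\le s\|\Gamma\|^2\le v(s+k^3).
\]
Counting pairs gives $n\le v^2/\kappa\le(s+k^3)^2/\kappa\le s^2/\kappa+k^6s$.
\end{proof}

\begin{corollary}\label{cor:gap}
There is an absolute constant $c>0$ such that the following holds for every
$\eps>0$ and all $d\ge d_0(\eps)$. If $N(d,k)\ge\eps d^2$, then
\[
 k(k-1)\le\frac1\eps\qquad\text{or}\qquad k\ge\frac{c\sqrt{\eps d}}{\log d}.
\]
\end{corollary}

\begin{proof}
Let $C$ be as in Theorem~\ref{thm:steiner}. If $k^C\le\sqrt d$, that theorem
gives $\eps\le1/\kappa+d^{-1/2}$. Since $\kappa$ is an integer, this forces
$\kappa\le1/\eps$ for large $d$. If $k^C>\sqrt d$, the first term in
Theorem~\ref{thm:general} is $o(d^2)$. Hence $\eps d^2=O(k^2d\log^2d)$.
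\end{proof}

\section{Concluding remarks}

These bounds depend on positivity. In characteristic $p$ the parameter $k$ is
defined only modulo $p$. The sets of $\binom{d+2}2$ midpoints constructed
in~\cite{SY} therefore have ratio $(k-1):k$ for every $k\equiv2\pmod p$.

We have not determined the order of $N(d,k)$ for all $k$. The natural guess is
\[
 N(d,k)\le\frac{d^2}{k(k-1)}+O(k^2d).
\]
Theorem~\ref{thm:steiner} has this first term but a larger error term.
Theorem~\ref{thm:general} has this second term up to logarithms, but loses a
further factor of $k$ in the first. That loss comes from
Lemma~\ref{lem:caps}(i), which allows two almost equilateral subsets to share
$3k$ points rather than one.

The best exponent in Theorem~\ref{thm:srg} lies between $8/3$ and $3$. A tight
spherical $4$-design in dimension $(2k-1)^2-3$ gives a strongly regular graph
with $r=k^2(2k-3)$ that is neither a Steiner graph nor a Latin square graph.
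So replacing $Ck^3$ by $o(k^3)$ would show that such designs exist in only
finitely many dimensions, which is a well-known open problem.

\end{document}
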